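\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{Index and Size of Instantons in 2-form Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider compact Einstein four-manifolds with $\Lambda=-3$ whose self-dual curvature is uniformly negative. These include the instantons of topological 2-form gravity. We prove that the number of unit balls needed to cover such a manifold lies between two constant multiples of its Euler number. For instantons it is therefore comparable to the index of the deformation complex. No bound on the full curvature or the injectivity radius is assumed. As consequences, the diameter and the rank of the fundamental group are at most linear in the Euler number, and the moduli space is finite.
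\end{abstract}

\newpage

The instantons of topological 2-form gravity are the four-dimensional Einstein metrics for which one half of the Weyl tensor vanishes. Their deformations were studied by Torre \cite{torre} and by Abe, Nakamichi and Ueno \cite{anu}, who found the index $h^0-h^1+h^2=5\chi-7\tau$ for the associated elliptic complex. When $\Lambda>0$, Hitchin's theorem \cite{hitchin} leaves only $S^4$ and $CP^2$. When $\Lambda<0$, Ref.\,\cite{anu} gives $h^0=0$ and the difference $h^2-h^1$. Fine, Krasnov and Singer \cite{fks} later proved that a compact Einstein metric is locally rigid whenever one chiral half of its curvature operator is negative definite. Thus $h^1=0$, and the index counts obstructions. Fine \cite{fine} showed that the instantons form a compact set if their diameters are bounded above and their volumes below.

These results do not say how large an instanton can be. Negative Einstein metrics in general can collapse and form cusps while the Euler number stays fixed \cite{ct,dehn}. For negatively curved or locally symmetric manifolds the diameter is controlled by the volume \cite{gromov,bs}, and so is the rank of the fundamental group \cite{gelander}. Those proofs need a sign for the sectional curvature, whereas here one half of the Weyl tensor is unrestricted.

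We show that the index itself measures the size. We use the orientation opposite to that of \cite{anu}, so that instantons have $W^+=0$ and the index reads $5\chi+7\tau$. Let $n(M)$ be the least number of unit balls which cover $M$.

\medskip
\noindent\textbf{Theorem.} \emph{For each $\kappa\in(0,1]$ there is a constant $C$ with the following property. Let $M$ be a closed connected oriented four-manifold with}
\begin{equation}
R_{\mu\nu}=-3g_{\mu\nu},\qquad Y\equiv 1-W^+\ge\kappa . \label{class}
\end{equation}
\emph{Then\\
(i) $C^{-1}\chi\le n(M)\le C\chi$;\\
(ii) the diameter of $M$ is at most $C\chi$, and $\pi_1(M)$ is generated by at most $C\chi$ elements;\\
(iii) up to isometry, only finitely many such manifolds have a given Euler number.}
\medskip

Instantons are the case $\kappa=1$. For them $\chi/3<5\chi+7\tau\le5\chi$, so (i) says that $n(M)$ is comparable to $h^2$, with universal constants. The main point is the upper bound in (i). A ball of bounded curvature which does not look one-dimensional will be shown to carry a low mode of a twisted Dirac operator, and the index limits the number of these. One-dimensional regions carry no such modes. They are controlled by the quantization of the Chern--Simons functional.

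\vskip 0.4cm

We first recall the fields of the 2-form formalism \cite{cdjm}. An oriented orthonormal coframe $e^0,\dots,e^3$ defines self-dual 2-forms $\Sigma^i=e^0\wedge e^i+\frac12\varepsilon_{ijk}e^j\wedge e^k$. The Levi-Civita connection $A^i$ on $\Lambda^+$ obeys
\begin{equation}
d\Sigma^i+\varepsilon_{ijk}A^j\wedge\Sigma^k=0,\qquad
F^i\equiv dA^i+\tfrac12\varepsilon_{ijk}A^j\wedge A^k=Y_{ij}\Sigma^j . \label{fields}
\end{equation}
The matrix $Y$ is symmetric with trace $3$, so $F^i\wedge F^i=2|Y|^2$ lies between $6$ and $18$ times the volume form. The characteristic numbers are
\begin{equation}
\int_M|\Rm|^2=8\pi^2\chi,\qquad \int_MF^i\wedge F^i=4\pi^2(2\chi+3\tau), \label{top}
\end{equation}
where $\Rm$ is the curvature operator. In particular
\begin{equation}
1\le2\chi+3\tau\le4\chi,\qquad \Vol M\ge2\pi^2/9 . \label{vol}
\end{equation}

Below, $c$ and $C$ are positive constants depending only on $\kappa$, unless we say otherwise. Geodesics are minimizing and have unit speed. By Bishop--Gromov comparison, a ball of fixed radius contains a bounded number of points of a set with fixed separation; we use this freely. We also use the theorem of Cheeger and Tian \cite[Theorem 0.8]{ct}: there are universal $\epsilon_0,K>0$ such that, for $r\le1$,
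\begin{equation}
\int_{B(x,r)}|\Rm|^2\le\epsilon_0\quad\Longrightarrow\quad |\Rm|\le Kr^{-2}\ \text{ on }B(x,r/2). \label{reg}
\end{equation}
It requires no lower bound on volume. The Einstein equation then bounds the derivatives of the curvature on smaller balls.

\vskip 0.4cm

Let $S_\pm$ be the spin bundles and $S^k$ the $k$-th symmetric power of $S_+$. For odd $k$ the twisted Dirac operator
\[
\D:\Gamma(S_+\otimes S^k)\to\Gamma(S_-\otimes S^k)
\]
is defined even if $M$ is not spin. The Atiyah--Singer theorem gives its index,
\begin{equation}
I_k=\frac{k+1}{24}\left[(k^2+2k-1)(2\chi+3\tau)+2\chi\right],\qquad \frac{\chi}{6}\le I_k\le Ck^3\chi . \label{index}
\end{equation}
The value $I_3=5\chi+7\tau$ is the index of \cite{anu}.

For large $k$ this operator has a spectral gap, as in the case of powers of a positive line bundle \cite{gu}. (For $Y=1$ see also \cite{sw}.) The curvature of $S^k$ is $\F=F^it_i$, where the skew-Hermitian generators $t_i$ have norm $k/2$ and $-t_it_i=k(k+2)/4$. The form $\F$ is self-dual, while the curvature of $S_-$ is anti-self-dual, so their wedge product vanishes. For a section $\psi$ of $S_-\otimes S^k$, the Bianchi identity therefore gives
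\[
d\langle\psi,\F\wedge\nabla\psi\rangle=\langle\nabla\psi\wedge\F\wedge\nabla\psi\rangle+\langle\psi,\F\wedge\F\,\psi\rangle .
\]
Here $-\F\wedge\F=-2(Y^2)_{ij}t_it_j\ge\kappa^2k(k+2)/2$, and the first term on the right is at most $Ck|\nabla\psi|^2$ in modulus. Integration yields $\|\nabla\psi\|^2\ge ck\|\psi\|^2$. A self-dual form acts trivially on $S_-$, so $\D\D^*=\nabla^*\nabla-3$. Hence there are $k_1$ and $c_1>0$ such that
\begin{equation}
\D\D^*\ge c_1k\qquad\text{for odd }k\ge k_1 . \label{gap}
\end{equation}
For these $k$ the kernel of $\D$ has dimension $I_k$, and the rest of the spectrum of $\D^*\D$ lies in $[c_1k,\infty)$. Call a section $\psi$ a \emph{low mode of level $k$} if $\|\D\psi\|^2<c_1k\|\psi\|^2$. By the min-max principle, \emph{at most $I_k$ low modes of level $k$ can have disjoint supports}.

The lower bound in (i) follows at once. Fix an odd $k\ge k_1$. An element $\psi$ of $\operatorname{Ker}\D$ satisfies $\Delta|\psi|^2\ge-C|\psi|^2$. The mean value inequality under a lower Ricci bound \cite{sc} gives $|\psi(x)|^2\le C\|\psi\|^2/\Vol B(x,1)$. This bounds the norm of the evaluation map at $x$, whose rank is at most $2(k+1)$. Summing over an orthonormal basis of the kernel and integrating, we get
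\begin{equation}
\frac\chi6\le I_k\le C\int_M\frac{dx}{\Vol B(x,1)}\le Cn(M). \label{lower}
\end{equation}

\vskip 0.4cm

We next describe the regions which look one-dimensional. Let $U_\delta(\gamma)$ be the closed $\delta$-neighborhood of a geodesic $\gamma$. The \emph{width} $w(x)\in(0,\infty]$ is the infimum of those $\delta$ for which some geodesic $\gamma:[-2,2]\to M$ has $d(x,\gamma(0))\le\delta$ and $B(x,1)\subset U_\delta(\gamma)$.

A limit of manifolds with a lower Ricci bound which contains an interval as an open subset is a line, a half-line, a circle or a segment \cite[Theorem 1.1]{kl}. Convergence to a circle, a segment or a point would force the total volume to zero, against (\ref{vol}). This gives the first of two facts.

\medskip
\noindent(A) \emph{A pointed Gromov--Hausdorff limit of manifolds satisfying (\ref{class}) is not a point. If it contains an open interval, it is $\mathbb R$ or $[0,\infty)$. This applies in particular when the widths of the base points tend to zero.}

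\medskip
\noindent(B) \emph{Given $\eta\in(0,1)$ and $L$, there is $C'=C'(\eta,L)$ such that the following holds when $w(x)$ is small enough in terms of $\eta$ and $L$. Let $\gamma:[0,l]\to M$ be a geodesic with $l\le L$ and $d(x,\gamma(t_0))\le1/4$ for some $t_0\in[1,l-1]$. Then}
\[
B(\gamma(t),s)\subset U_{C'w(x)}(\gamma)\qquad\text{\emph{whenever} }[t-s,t+s]\subset[\eta,l-\eta].
\]

To prove (B), say that $\gamma$ is $\delta$-thin on an interval $J$ if $B(\gamma(t),2\delta)\subset U_\delta(\gamma)$ for all $t\in J$. In that case
\begin{equation}
B(\gamma(t),s)\subset U_\delta(\gamma)\qquad\text{if }[t-s-\delta,t+s+\delta]\subset J, \label{thin}
\end{equation}
since a geodesic of length less than $s$ from $\gamma(t)$ can have no first point of exit from $U_\delta(\gamma)$.

Suppose a ball $B(\gamma(t),r)$, with $[t-r,t+r]\subset[0,l]$, is within Gromov--Hausdorff distance $\epsilon$ of $[-r,r]$. Then it lies in $U_{4\epsilon}(\gamma)$. Indeed, a map to $[-r,r]$ with distortion $2\epsilon$ sends the part of $\gamma$ in the ball to a $2\epsilon$-dense set. Applying this to $B(\gamma(t_0),1/2)$ shows that $\gamma$ is $Cw(x)$-thin on $[t_0-1/4,t_0+1/4]$.

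Now we use the theorem of Colding and Naber \cite[Theorem 1.1]{cn}. For $t,t'\in[\eta/2,l-\eta/2]$ with $|t-t'|\le\eta/4$, and $r\le r_0(\eta)$, it gives
\[
d_{GH}\bigl(B(\gamma(t),r),B(\gamma(t'),r)\bigr)\le C(\eta)\,r\,|t-t'|^{\alpha_0},
\]
with a universal $\alpha_0>0$. Take $r=100\delta$, and choose $\theta=\theta(\eta)\le\eta/4$ so that the right side is less than $\delta$ for $|t-t'|\le\theta$. Let $\gamma$ be $\delta$-thin on $J$, and let $t\in J$ be at least $101\delta$ from its ends. By (\ref{thin}), $B(\gamma(t),r)$ is $2\delta$-close to $[-r,r]$. So $B(\gamma(t'),r)$ is $3\delta$-close to it and lies in $U_{12\delta}(\gamma)$. Thus for small $\delta$ the geodesic is $12\delta$-thin on $J$ enlarged by $\theta/2$ at each end, as long as we stay in $[\eta/2,l-\eta/2]$. After at most $2L/\theta$ such steps, (\ref{thin}) gives (B).

\vskip 0.4cm

We now construct low modes. The construction combines Gaussian peak sections \cite{donaldson} with the principle that invariant states live on the zero set of the moment map \cite{gs}.

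\medskip
\noindent(C) \emph{For each $\delta>0$ there is $k_0$ with the following property. If $\int_{B(x,1)}|\Rm|^2\le\epsilon_0$, then either $B(x,1/2)$ supports a low mode of some odd level $k\in[k_1,k_0]$, or $w(y)\le\delta$ for some $y\in B(x,5)$.}
\medskip

Suppose that $(M_i,x_i)$ violates this with $k_0=i$. By (\ref{reg}), the exponential map at $x_i$ is a local diffeomorphism on a ball $\tilde B$ of fixed small radius. Let $\Gamma_i$ be its pseudo-group of local deck transformations. We use Fukaya's description of the limit \cite[Section 3]{fukaya}. Along a subsequence the pulled-back metrics converge smoothly, and $\Gamma_i$ converges to a local Lie group $G$ of isometries whose Lie algebra $\mathfrak g$ is nilpotent. Near its base point, the limit of $(M_i,x_i)$ is $\tilde B/G$.

Choose a point $o$ near the center of $\tilde B$ whose orbit has the maximal dimension $d$. If $\xi\in\mathfrak g$ vanishes at $o$, then $\operatorname{ad}\xi$ is both semisimple and nilpotent. So $\xi$ is central and vanishes along the orbit. It also acts trivially on the normal space, by maximality of $d$, and hence $\xi=0$. Thus $\dim\mathfrak g=d$, and the isotropy group $H$ of $o$ is finite.

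If $d\ge3$, the limit is a point or contains an open interval. By (A) it is a line or a half-line, and there are points $y_i\in B(x_i,5)$ with $w(y_i)\to0$. This is excluded, so $d\le2$. We can therefore choose a unit vector $u\in\Lambda^+_o$ with
\begin{equation}
u\perp(\nabla\xi)^+(o)\qquad\text{for all }\xi\in\mathfrak g . \label{moment}
\end{equation}

Use normal coordinates $z$ and the radial gauge at $o$, in which $A^i=\frac12\iota_zF^i(o)+O(|z|^2)$. Let $v\in S_+$ be a unit eigenvector of the rotation about $u$. On $v^k$ the connection acts as the scalar $\pm\frac{ik}2\langle A,u\rangle$, up to an error $O(\sqrt k|z|)$. The 2-form $\langle F(o),u\rangle$ is $b=|Yu|$ times a K\"ahler form. The flat Dirac operator in this constant field has the zero mode $e^{-kb|z|^2/8}v'$, where $v'\in S_+$ is a unit eigenvector of the rotation about $Yu$. Put
\[
\phi=\beta(|z|)\,e^{-kb|z|^2/8}\,v'\otimes v^k ,
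\]
where $\beta$ is a cutoff with small fixed support, equal to $1$ near $0$. The errors in $\D\phi$ are $O(1+\sqrt k|z|+k|z|^2)$ times the Gaussian. Hence
\begin{equation}
|\D\phi|\le Ce^{-kb|z|^2/16}. \label{error}
\end{equation}
In this argument constants may depend on the limit, but not on $k$.

The same formula defines a section $\phi_i$ for the $i$-th metric. Let $\psi_i$ be its push-forward to $M_i$, obtained by summing over preimages. It is supported in $B(x_i,1/2)$. In terms of $L^2$ products on $\tilde B$,
\[
\|\psi_i\|^2=\sum_{f\in\Gamma_i}(\phi_i,f\phi_i),\qquad \|\D\psi_i\|^2=\sum_{f\in\Gamma_i}(\D\phi_i,f\D\phi_i).
\]
Normalize the counting measure of $\Gamma_i$ so that the elements moving $o$ by at most a fixed small distance have mass one. By packing, these measures are locally bounded. A subsequence converges to a non-zero measure $df$ on $G$ which is invariant under left and right translations, that is, to a Haar measure. The normalized sums converge to
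\[
P_k=\int_G(\phi,f\phi)\,df,\qquad Q_k=\int_G(\D\phi,f\D\phi)\,df .
\]
Only elements $f=e^\xi h$ with $h\in H$ and $\xi$ small contribute. For these, $|z|^2+|f^{-1}z|^2\ge c(|z|^2+|\xi|^2)$, so (\ref{error}) gives $|Q_k|\le Ck^{-2-d/2}$.

We turn to $P_k$. If $hu\ne u$, the contribution of $h$ is exponentially small in $k$, since it contains the $k$-th power of the overlap of two non-proportional unit spinors. If $hu=u$, then $h$ also fixes $Yu$, and $h\phi=\zeta^{k\pm1}\phi$. Here $\zeta^{2|H|}=1$, and the sign does not depend on $h$. We take $k\equiv\mp1$ modulo $2|H|$, so that all such $h$ contribute the same amount as $h=1$.

Let $\sigma(\xi,z)\in\mathrm{SU}(2)$ represent $e^\xi$ on $S_+$ in our gauge, with $\sigma(0,z)=1$. For $h=1$ the integrand is $e^{-k\Psi}$ times a smooth amplitude which is non-zero at the origin, where
\[
\Psi(\xi,z)=\tfrac b8\left(|z|^2+|e^{-\xi}z|^2\right)-\log\langle v,\sigma(\xi,z)v\rangle .
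\]
By (\ref{moment}), $\Psi$ and $d\Psi$ vanish at the origin. Also $\operatorname{Re}\Psi\ge c(|z|^2+|\xi|^2)$. Rescale both variables by $k^{-1/2}$ and apply dominated convergence. Then $k^{2+d/2}P_k$ tends to a non-zero multiple of a Gaussian integral whose quadratic form has positive definite real part. Such an integral is never zero.

So $|Q_k/P_k|\le C<c_1k$ for some large odd $k$. For this $k$ and large $i$ the section $\psi_i$ is a low mode. This contradiction proves (C).

\vskip 0.4cm

It remains to count the points of small width. Where the curvature is bounded, their neighborhoods are described by the fibration and invariant metric of Cheeger, Fukaya and Gromov \cite[Sections 2--4]{cfg}. We need only the case of a one-dimensional base.

\medskip
\noindent(D) \emph{Let $L\ge1$ and $\epsilon>0$. Suppose that $g$ is Einstein, $\gamma:[-4L,4L]\to M$ is a geodesic, and $|\Rm|\le K$ on $B(\gamma(0),4L)\subset U_\delta(\gamma)$, with $\delta$ small in terms of $L$ and $\epsilon$. Then some open set containing $B(\gamma(0),2L)$ carries a metric $g'$ which is $\epsilon$-close to $g$ in $C^3$, and has a covering of degree at most a universal $m$ on which}
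\[
g'=dr^2+h_r\quad\text{\emph{on} } J\times(\Gamma\backslash N).
\]
\emph{Here $J$ is an interval, $N$ is $\mathbb R^3$ or the Heisenberg group, $\Gamma$ is a lattice, and $h_r$ is left-invariant. The levels of $r$ have second fundamental form at most $C(K)$, and their diameters tend to zero with $\delta$.}
\medskip

Since the levels are small and the Hessian of $r$ is bounded, a geodesic of length one crosses them with $|dr/dt|\ge1/2$. Projection along the $r$-lines over a bounded distance is Lipschitz. Consequently, for $y\in B(\gamma(0),L)$,
\begin{equation}
c\,w(y)\le\text{intrinsic diameter of the level through }y\le C\,w(y), \label{diam}
\end{equation}
with constants independent of $L$. The number $\epsilon$ will be a small constant depending only on $\kappa$.

We shall apply (D) also to rescaled metrics $\rho^{-2}g$, with $\rho\le1$. Let $\delta$ now be the radius of the tube measured in $g$. If
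\begin{equation}
\delta\le c_0\rho^5 , \label{small}
\end{equation}
where $c_0$ is a small constant, we call the resulting levels \emph{slices}. A slice has diameter at most $C\delta$ and area at most $C\delta^3$.

Let $S$ be a slice with a chosen unit conormal $e^0$, and let $\hat S=\Gamma\backslash N$ be its cover. There is a left-invariant orthonormal coframe for $g'$ on $\hat S$ with $d\sigma^1=d\sigma^2=0$ and $d\sigma^3=\lambda\,\sigma^1\wedge\sigma^2$. The Gauss equation gives $|\lambda|\le C/\rho$. The Gram--Schmidt process turns the $\sigma^i$ into a $g$-orthonormal coframe $e^i$, and so gives a frame $\Sigma^i$ of $\Lambda^+$ over $\hat S$. In this frame write $A^i=a_{ij}e^j$ along $\hat S$. Then $|a|\le C\rho^{-1}$, and the derivatives of $a$ and $Y$ along $\hat S$ are at most $C\rho^{-2}$ and $C\rho^{-3}$. Equation (\ref{fields}) restricts to
\begin{equation}
dA^i=(Y-\cof a)_{ij}*e^j , \label{restrict}
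\end{equation}
where $*$ is the Hodge star of $\hat S$ and $\cof a$ is the matrix of cofactors.

For $p=1,2$, the form $e^p$ differs by $O(\delta\rho^{-1})$ from a constant combination of $\sigma^1$ and $\sigma^2$, which is closed. Wedge (\ref{restrict}) with this closed form and integrate. We find that $(Y-\cof a)_{ip}$ has mean $O(\delta\rho^{-3})$. Its oscillation is of the same order, so
\begin{equation}
(\cof a)_{ip}=Y_{ip}+O(\delta\rho^{-3}),\qquad p=1,2 . \label{cof}
\end{equation}
Put $T=a^tY$ and $\alpha=\det a$. Multiplying (\ref{cof}) by $a^t$ gives
\begin{equation}
T_{ip}=\alpha\,\delta_{ip}+O(\delta\rho^{-4}),\qquad p=1,2 . \label{T}
\end{equation}
We compute $(\cof T)_{11}$ in two ways. By (\ref{T}) it is $\alpha T_{33}+O(\delta\rho^{-5})$. By (\ref{cof}) and the identity $\cof T=(\det Y)(\cof a)^tY^{-1}$, it is $\det Y+O(\delta\rho^{-3})$. Hence, if $c_0$ is small,
\begin{equation}
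\alpha T_{33}=\det Y+O(\delta\rho^{-5})\ge\kappa^3/2 . \label{prod}
\end{equation}

The Chern--Simons form $A^i\wedge F^i-\frac16\varepsilon_{ijk}A^i\wedge A^j\wedge A^k$ is a primitive of $F^i\wedge F^i$. Its density on $\hat S$ is
\[
\operatorname{tr}T-\alpha=\alpha+T_{33}+O(\delta\rho^{-4}).
\]
By (\ref{prod}) this has constant sign and modulus at least $\kappa^{3/2}$. Let $\cs(S)$ be its integral divided by the degree of $\hat S\to S$. This number changes sign with the conormal, and
\begin{equation}
\kappa^{3/2}\Area S\le|\cs(S)|\le C\delta^2 . \label{cs}
\end{equation}

Let $X$ be a compact domain bounded by one or two slices, with outward conormals. The relative Pontrjagin number is an integer, and the Chern--Simons invariant modulo $4\pi^2$ is multiplicative under coverings. Therefore
\[
\int_XF^i\wedge F^i-\sum_{S\subset\partial X}\cs(S)\in\frac{4\pi^2}{m!}\,\mathbb Z .
\]
When $c_0$ and $\Vol X$ are small, every term on the left is small. We then have the exact identity
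\begin{equation}
\int_XF^i\wedge F^i=\sum_{S\subset\partial X}\cs(S). \label{exact}
\end{equation}

We shall compare (\ref{exact}) with a volume estimate. Let $\eta\le1/100$. Suppose that every geodesic from a point $p$ to $X$ meets the slice $S$, first at distance at least $1/2$ from $p$, and ends at most $4\eta$ later. Bishop comparison in polar coordinates about $p$ gives $\Vol X\le C_0\eta\Area S$, with $C_0$ universal. We fix $\eta$ so that $18C_0\eta<\kappa^{3/2}$. By (\ref{cs}), in this situation
\begin{equation}
0<\int_XF^i\wedge F^i<|\cs(S)| . \label{short}
\end{equation}
We also take $c_0$ so small that all slices have diameter less than $\eta/10$.

\vskip 0.4cm

These estimates give a thin tube a preferred direction, even where its curvature is large. Let $R\ge10$ be a constant, to be fixed below, and put
\[
\E(x)=\int_{B(x,20R)}|\Rm|^2 .
\]
Call $x$ \emph{narrow} if
\begin{equation}
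w(x)\le\delta_*\,(1+\E(x))^{-5}, \label{narrow}
\end{equation}
where the small constant $\delta_*$ is chosen last.

Let $x$ be narrow, and let $\gamma\subset B(x,19R)$ be a geodesic as in (B). \emph{Every subinterval of $[\eta,l-\eta]$ of length $\eta$ contains a point of a slice.} To see this, place $j=\lfloor\E(x)/\epsilon_0\rfloor+1$ disjoint balls of radius $8\rho=\eta/4j$ along its middle half. One of them satisfies the hypothesis of (\ref{reg}). By (B) and (\ref{narrow}), the tube there satisfies (\ref{small}), so (D) applies at scale $\rho$ with $L=1$. The slice obtained separates the tube. We call a slice which separates the tube a \emph{cross-section}.

By (A), the ball $B(x,20R)$ is as close as we please to a ball in $\mathbb R$ or $[0,\infty)$. \emph{There is no endpoint within distance $12R$ of $x$.} Suppose there were one. Take a point $p$ at distance $3/2$ from $x$, on the side away from the endpoint. Let $y$ be a point farthest from $p$ on the compact side which contains the endpoint. Fact (B) applies to a geodesic from $p$ to $y$, so there is a cross-section $S$ at distance between $2\eta$ and $3\eta$ from $y$. It cuts off a compact domain $X$ with $\partial X=S$. By the choice of $y$, (\ref{short}) holds for $X$. But (\ref{exact}) says that $\int_XF^i\wedge F^i=|\cs(S)|$, a contradiction.

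It follows that there is a geodesic $\gamma:[-11R,11R]\to M$, with $\gamma(0)$ close to $x$, such that
\begin{equation}
B(x,10R)\subset U_{Cw(x)}(\gamma). \label{tube}
\end{equation}
Coorient the cross-sections of this tube by $\dot\gamma$. Suppose $S'$ lies beyond $S$, at a distance between $\eta$ and $3\eta$. Apply (\ref{exact}) and (\ref{short}) to the region between them, with $p$ on $\gamma$ a unit distance before $S$. We get
\[
0<\cs(S')-\cs(S)<|\cs(S)| .
\]
So $\cs(S)$ and $\cs(S')$ have the same sign. Passing through intermediate cross-sections, we conclude that \emph{$\cs$ has the same sign on all cross-sections in $B(x,9R)$}. By (\ref{exact}), $|\cs|$ decreases in one direction along the tube. We call this direction \emph{downstream}.

If $y\in B(x,5R)$ is also narrow, the cross-sections near $y$ serve for both tubes. Hence the two notions of downstream agree. For each narrow $x$, let $\Phi(x)$ be $|\cs|$ of a chosen cross-section within $\eta$ of $x$. If $y$ is narrow and lies between $1$ and $5R$ downstream of $x$, then (\ref{exact}) gives
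\begin{equation}
\Phi(y)\le\Phi(x)-6\min_{z\in M}\Vol B(z,1/4). \label{mono}
\end{equation}

Let $x^+$ be the point of $\gamma$ at distance $R$ downstream of the narrow point $x$. We claim that $R$ can be fixed so that
\begin{equation}
w(x^+)\le Cw(x)\ \text{ always},\qquad w(x^+)\le\tfrac12w(x)\ \text{ if }\E(x)\le\epsilon_0 . \label{shrink}
\end{equation}
The first inequality follows from (\ref{tube}). For the second, apply (D) with $\rho=1$ and $L=2R$, and let $r$ increase upstream. The levels are cross-sections, and $\cs>0$ for the conormal $dr$.

We now work with the invariant metric $g'$, for which the curvature equation in (\ref{fields}) holds up to $O(\epsilon)$. In the coframe $\sigma^i$ the matrix $a$ is constant on each level. The torsion equation in (\ref{fields}) restricts to $\varepsilon_{ijk}a_{jk}=0$, since $d*\sigma^i=0$. So $a$ is symmetric. With $\Pi=\operatorname{diag}(0,0,1)$, equation (\ref{restrict}) becomes $Y=\cof a+\lambda a\Pi+O(\epsilon)$. Hence
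\[
T^t=Ya=\alpha+\lambda\,a\Pi a+O(\epsilon)
\]
is symmetric up to $O(\epsilon)$. Equations (\ref{T}) and (\ref{prod}) hold with errors $O(\epsilon)$, by the same algebra. Thus $T=\operatorname{diag}(\alpha,\alpha,T_{33})+O(\epsilon)$. The entries are bounded, $\alpha T_{33}\ge\kappa^3/2$, and they are positive because $\cs>0$. For small $\epsilon$ it follows that $\det a\ge c$ and that the symmetric part of $T$ is at least $c$.

In particular, the invariant quadratic form $q_r=A^i\otimes A^i$ on $N$ lies between $ch_r$ and $Ch_r$. Pass to an invariant coframe $e^i$ which is parallel along the $r$-lines. On each level this is a constant rotation, which leaves $q_r$ unchanged and conjugates $T$. In the new frame $A^i$ has no $dr$ component, and (\ref{fields}) reads $\partial_rA^i=Y_{ij}e^j+O(\epsilon)$. Therefore
\[
\partial_rq_r=(T+T^t)_{ij}\,e^i\otimes e^j+O(\epsilon)\ge c\,q_r .
\]
So $h_{r-s}\le Ce^{-cs}h_r$, and (\ref{diam}) gives $w(x^+)\le Ce^{-cR}w(x)$. These constants do not depend on $R$. Fixing $R$ large, and then $\delta_*$ small, proves (\ref{shrink}).

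\vskip 0.4cm

We can now count. From a narrow point $x_0$, form the \emph{chain} $x_{j+1}=x_j^+$, and stop at the first point $x_\ell$ which is not narrow. The chain does stop, by (\ref{mono}) and $\Phi\ge0$. By (\ref{shrink}),
\[
\log w(x_{j+1})\le\log w(x_j)-\log2+C\E(x_j).
\]
On the other hand, (\ref{narrow}) gives $\log w(x_0)\le\log\delta_*$ and $\log w(x_\ell)>\log\delta_*-5\E(x_\ell)$. Summing over $j$, we obtain
\begin{equation}
\ell\le C\sum_{j=0}^{\ell}\E(x_j)\le C\sum_{j=0}^{\ell-1}\int_{B(x_j,22R)}|\Rm|^2 . \label{length}
\end{equation}

Take a maximal $1$-separated set of narrow points. Select a point of it with the largest $\Phi$, form its chain, and delete from the set all points within $5R$ of that chain. Repeat until the set is empty. We claim that the narrow points of all the selected chains are $R/2$-separated.

Within one chain, suppose $d(x_j,x_n)<R/2$ with $j<n<\ell$. Then $x_{j+1}$ lies more than a unit downstream of $x_n$, so $\Phi(x_{j+1})<\Phi(x_n)$. This is impossible, since $\Phi$ decreases along the chain.

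Now let a chain $(y_j)$ be selected after a chain $(z_n)$. Suppose that $y_j$ is its first narrow point within $R$ of some narrow $z_n$. Then $j\ge1$, because $y_0$ was not deleted. Up to a small error, $y_{j-1}$ lies between $0$ and $2R$ upstream of $z_n$, in the same tube. If $n\ge2$, it is within $R$ of $z_n$, $z_{n-1}$ or $z_{n-2}$, against the choice of $j$. If $n\le1$, the choice of $j$ forces it to lie more than a unit upstream of $z_0$. Then $\Phi(y_0)\ge\Phi(y_{j-1})>\Phi(z_0)$, against the order of selection. This proves the claim.

The balls in (\ref{length}), taken over all selected chains, therefore have bounded overlap. By (\ref{top}) the sum of the lengths $\ell$ is at most $C\chi$. Hence \emph{the narrow points can be covered by $C\chi$ unit balls}.

Finally take a maximal $1$-separated subset of $M$; its cardinality is at least $n(M)$. By (\ref{top}), at most $C\chi$ of its points $x$ have $\int_{B(x,21R)}|\Rm|^2>\epsilon_0$. To the other points we apply (C) with $\delta=\delta_*(1+\epsilon_0)^{-5}$. The balls $B(x,1/2)$ are disjoint, so at most $\sum_{k\le k_0}I_k\le C\chi$ of them support a low mode. Each remaining point is within distance $5$ of a narrow point, so these also number at most $C\chi$. Together with (\ref{lower}), this proves (i).

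\vskip 0.4cm

Since $M$ is connected, its diameter is at most $2n(M)$. For the fundamental group we use the Margulis lemma of Kapovitch and Wilking \cite[Theorem 1]{kw}. It gives a universal $r_1>0$ such that the image of $\pi_1(B(x,r_1))$ in $\pi_1(M)$ has a nilpotent subgroup of bounded index with at most four generators. This image is thus generated by boundedly many elements. Cover $M$ by the balls of radius $r_1/10$ about a maximal $r_1/10$-separated set, and join the centers of intersecting balls by geodesics. By (i), this graph has at most $C\chi$ vertices and edges. Every loop is homotopic to a product of edges and of loops in the balls of radius $r_1$ about the vertices. This proves (ii).

For (iii), take a sequence of manifolds satisfying (\ref{class}) with fixed $\chi$. The diameters are bounded by (ii), and the volumes are bounded below by (\ref{vol}). The rest is Fine's argument. If the curvature were unbounded, rescaling at its maxima would give a non-flat Ricci-flat ALE limit \cite{anderson,bkn}. This limit has $W^+=0$, because $Y$ is bounded. Its universal cover is then a hyper-K\"ahler ALE space and contains a holomorphic sphere \cite{kronheimer}. By the main theorem of \cite{fine}, no such space arises as a limit of Einstein metrics with $Y$ definite. Hence a subsequence converges smoothly to a metric satisfying (\ref{class}). That metric is isolated among Einstein metrics \cite{fks}, so the subsequence is eventually constant up to isometry. This proves (iii).

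Two examples show that the theorem is sharp. There are closed hyperbolic four-manifolds with $b_1>0$ \cite{millson}. The cyclic covers of one of them have diameter and Euler number both proportional to the degree, so the linear diameter bound cannot be improved. A product of two hyperbolic surfaces has $Y=\operatorname{diag}(3,0,0)$, and its diameter is unbounded when a curve in one factor is pinched. So the condition $\kappa>0$ cannot be dropped.

\vskip 0.4cm

We have shown that, for negative cosmological constant, the index of 2-form gravity determines the covering number of an instanton up to a universal factor. The argument does not need $W^+=0$, and applies to all Einstein metrics with uniformly negative self-dual curvature.

The constants come from compactness arguments and are not explicit. We have not estimated the number of points in the moduli space. That would require an effective curvature bound, which (i) does not provide. We have also not decided whether a compact smooth instanton with $\Lambda<0$ must be real or complex hyperbolic. Any other example would obey the same linear bounds as these.

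\end{document}
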